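\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\mathrm d}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\sm}{\mathsf m}
\newcommand{\spd}{\frac{2}{\beta N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
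\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Lim}{Lim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{Large deviations for the outliers of matrices in generic position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish the large deviation principle for the largest eigenvalue of $A+UBU^*$ in the presence of outliers, and we compute the exponential rate of the upper tail of the spectral radius in the single ring theorem. Both results follow from large deviation theorems for the spectrum of an arbitrary polynomial in spiked deterministic matrices and Haar orthogonal or unitary matrices.
\end{abstract}

\section{Introduction}
Two matrices are in generic position when one of them has been conjugated by a Haar distributed orthogonal or unitary matrix. Voiculescu \cite{Voi} showed that such matrices are asymptotically free, which determines the bulk of the spectrum of any self-adjoint polynomial in them. Collins and Male \cite{CM} proved that no eigenvalue leaves the bulk when the deterministic matrices converge strongly, and the outliers created by spikes were located in \cite{BBCF,BBC}. The basic non-Hermitian example is $UA$, whose eigenvalues fill a single ring \cite{GKZ,GZ}. Much less is known about the probability of finding an eigenvalue at a wrong place, or of not finding an expected outlier.

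The closest result is due to Guionnet and Ma\"ida \cite{GM}. They proved a large deviation principle (LDP) for the largest eigenvalue of $A+UBU^*$ under a condition that prevents $A$ and $B$ from creating outliers. Mergny and Potters \cite{MP} gave a physics derivation of the right tails of sums and products, and Boursier and Guionnet \cite{BoG} treated an outlier when one summand is a GOE matrix. For polynomials, an LDP was obtained by Austin \cite{Aus} for Haar unitaries without deterministic matrices, and by Guionnet, Husson and Reker \cite{GHR} for GOE and GUE matrices. The latter authors observe in passing that Austin's theorem does not extend easily to deterministic matrices. On the non-Hermitian side, large deviations of the spectral radius are known for Ginibre matrices \cite{XZ} and for classes of matrices with i.i.d.\ entries \cite{Han}. For the single ring with general singular values, we are aware of non-sharp upper bounds \cite{BG}, of an exact formula for the mean density in the unitary case \cite{WF}, and of a recent study of non-Hermitian spherical integrals \cite{BP}, but of no large deviation theorem.

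\medskip
In this article, we prove that the spectrum of any self-adjoint polynomial in Haar and spiked deterministic matrices, seen as a random compact set, satisfies an LDP. In particular, the largest eigenvalue of $A+UBU^*$ satisfies a full LDP whether or not there are outliers. We also compute the cost of placing an eigenvalue at a given point, for polynomials that need not be self-adjoint. For sums and for the single ring, this cost is an explicit entropy.

\medskip
The main idea comes from \cite{GHR}. One linearizes $P-z$ into a pencil $L$, tilts the law by the spherical integral of $\exp(-\theta\|Lw\|_2^2)$, and sends $\theta$ to infinity. This builds on the tilting method of \cite{GH} and the linearization trick of \cite{HT}. For Haar matrices, $Lw=0$ says that $U$ maps one family of vectors onto another. The annealed integral therefore measures the volume of the vectors $w$ for which two Gram matrices agree, and we compute this volume. To describe the absence of eigenvalues we follow the plan of \cite{Aus}, which goes through the Gram matrix of the orbit of a random vector. We obtain the LDP for that Gram matrix from the same annealed integral, and we remove unwanted outliers by resampling.

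\subsection{Assumptions on the Model}
Let $\beta\in\{1,2\}$, with $\K=\R$ if $\beta=1$ and $\K=\C$ if $\beta=2$. A \emph{polynomial} is a non-commutative polynomial with coefficients in $\K$, independent of $N$, in the letters $U_j,U_j^*$ ($1\le j\le k$) and $D_i,D_i^*$ ($1\le i\le p$). We study $P_N=P(U,D)$ in the following setting.

\begin{assumption}\label{ass}
The matrices $U_1,\dots,U_k$ are independent and Haar distributed on $O(N)$ if $\beta=1$, and on $U(N)$ if $\beta=2$. The matrices $D_i=F_i\oplus D_i^0$ are deterministic with entries in $\K$. The spike blocks $F_i$ have a fixed size $s\ge0$ and do not depend on $N$. The family $D^0$ converges strongly to a family $d$ in a $C^*$-algebra with a faithful tracial state $\tau$. This means that $\frac1N\Tr Q(D^0)\to\tau(Q(d))$ and $\|Q(D^0)\|\to\|Q(d)\|$ for every complex $*$-polynomial $Q$.
\end{assumption}

Strong convergence extends automatically to matrices of polynomials \cite{Male}. We denote by $u=(u_1,\dots,u_k)$ free Haar unitaries that are free from $d$, realized in the reduced free product, whose trace is again called $\tau$. If $P$ is self-adjoint, $\mu_P$ is the distribution of $P(u,d)$ and $r_P=\max\supp\mu_P$.

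\subsection{Main Results}
All large deviation statements have speed $\beta N/2$. We write $\Lim_{\eps,N}a_{\eps,N}=a$ when both $\lim_{\eps\downarrow0}\liminf_N a_{\eps,N}$ and $\lim_{\eps\downarrow0}\limsup_N a_{\eps,N}$ equal $a$. The smallest singular value is denoted by $\smin$.

\begin{theorem}\label{thm-point}
Under Assumption~\ref{ass}, for every polynomial $P$ there is a good rate function $I_P$ on $\C$, given by Theorem~\ref{thm-pencil} below, with the following properties.
\begin{itemize}
\item[(i)] For every $z\in\C$, $\ \Lim_{\eps,N}\spd\ln\P(\smin(P_N-z)\le\eps)=-I_P(z)$.
\item[(ii)] For every closed set $\Gamma\subset\C$,
$$\limsup_{N\to\infty}\spd\ln\P(\Spec P_N\cap \Gamma\neq\emptyset)\le-\inf_\Gamma I_P .$$
Let $O\subset\C$ be open. If $P$ is self-adjoint, or if $O$ lies in the unbounded component $\Omega_P$ of $\{I_P>0\}$, then
$$\liminf_{N\to\infty}\spd\ln\P(\Spec P_N\cap O\neq\emptyset)\ge-\inf_O I_P .$$
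\item[(iii)] $I_P$ vanishes on $\Spec P(u,d)$. If $s=0$, it vanishes nowhere else.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-full}
Let Assumption~\ref{ass} hold.
\begin{itemize}
\item[(i)] If $P_1,\dots,P_r$ are self-adjoint, then $(\Spec P_{1,N},\dots,\Spec P_{r,N})$ satisfies an LDP for the Hausdorff distance, with the good rate function defined in \eqref{eq-fullrate}.
\item[(ii)] If $P$ is self-adjoint, its largest eigenvalue $\lambda_1(P_N)$ satisfies an LDP with a good rate function $J_P$. Let $x_*\ge r_P$ be the largest real zero of $I_P$. Then $J_P=+\infty$ on $(-\infty,r_P)$. On $[x_*,\infty)$, $J_P$ is equal to $I_P$ and is non-decreasing.
\end{itemize}
\end{theorem}

If $s=0$, then $x_*=r_P$, so $I_P$ determines $J_P$ entirely. If there is an outlier, the values of $J_P$ on $[r_P,x_*)$ give the cost of pulling it back. They are described by \eqref{eq-fullrate}, but we have no finite-dimensional formula for them.

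\medskip
For the applications, call a sequence of self-adjoint matrices $A=F_A\oplus A^0$ \emph{spiked with limit} $(\mu_A,\Sigma_A)$ if $F_A$ is a fixed $s\times s$ matrix, the empirical measure of $A^0$ converges to a compactly supported $\mu_A$, $\Spec A^0$ converges to $\supp\mu_A$, and $\Sigma_A=\supp\mu_A\cup\Spec F_A$. We write $H(\mu|\nu)$ for the relative entropy $\int\ln\frac{\dx\mu}{\dx\nu}\dx\mu$.

\begin{corollary}\label{cor-sum}
Let $A$ and $B$ be spiked with limits $(\mu_A,\Sigma_A)$ and $(\mu_B,\Sigma_B)$. Then Theorems~\ref{thm-point} and~\ref{thm-full} hold for $P_N=A+UBU^*$. Let $z\in\R\setminus\supp(\mu_A\boxplus\mu_B)$, and suppose that $\mu_A(\{z-c\})+\mu_B(\{c\})<1$ for all $c$. Then
$$I_P(z)=\inf_{\nu,\nu'}\big\{H(\mu_A|\nu)+H(\mu_B|\nu')+\ln\Var\nu\big\}-2\int\ln|z-x|\,\dx(\mu_A\boxplus\mu_B)(x).$$
The infimum runs over the probability measures $\nu$ on $\Sigma_A$ and $\nu'$ on $\Sigma_B$ whose means add up to $z$ and whose variances are equal and positive.
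\end{corollary}

The formula holds in the inner gaps of the spectrum as well as beyond its edges. It also covers products. Indeed, if $A$ is uniformly positive definite, then $A^{1/2}UBU^*A^{1/2}-z$ is congruent to the sum $-zA^{-1}+UBU^*$.

\begin{corollary}\label{cor-ring}
Suppose that $A^*A$ is spiked with limit $(\mu,\Sigma)$, and that $b^2=\int x\,\dx\mu>0$. For every $r>b$ with $r^2\ne\max\Sigma$,
$$\lim_{N\to\infty}\spd\ln\P\big(UA\text{ has spectral radius}\ge r\big)=-\Lambda(r^2),$$
where $\Lambda(y)$ is the minimum of $H(\mu|\nu)$ over the probability measures $\nu$ on $\Sigma$ with mean~$y$.
\end{corollary}

Here $b$ is the outer radius of the ring. For example, if $A$ is a projection of rank about $\alpha N$, then $\Lambda(y)=\alpha\ln\frac\alpha y+(1-\alpha)\ln\frac{1-\alpha}{1-y}$. For $\beta=2$, this agrees with the explicit eigenvalue law of truncated unitary matrices \cite{ZS}. The lower tail of the spectral radius is not treated here.

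\subsection{General Notation}
We write $\|\cdot\|$ for the operator norm, and $\|\cdot\|_2$ for the Euclidean and Hilbert--Schmidt norms. Lebesgue measure on $\K^n$, denoted by $\dx w$ or $\vol$, is normalized so that
$$\int e^{-\frac\beta2\langle w,Tw\rangle}\dx w=(\det T)^{-\beta/2}\qquad\text{for }T>0 .$$
The case $T=\Id$ defines a standard Gaussian vector. The closed $\eps$-neighborhood of a set $K$ is $K^\eps$. A sequence of events is \emph{negligible} if $\frac1N\ln\P\to-\infty$. Constants $c,C>0$ never depend on $N$.

Let $\mathcal A$ be the closed unital $\K$-algebra generated by $d$ and $d^*$. On $\ell\times\ell$ matrices we use $\tau_\ell=\Tr\otimes\tau$, so that $\tau_\ell(\Id)=\ell$. The notation $T>0$ means that $T$ is positive and invertible.

\section{Preliminaries}

\subsection{Concentration}
Let $G$ be a product of $k$ orthogonal or unitary groups of dimensions at least $N/2$, with its Haar measure and the Hilbert--Schmidt distance. It has at most $2^k$ connected components. If a set $E$ has conditional probability at least $1/2$ in a component $G'$, then \cite[Ch.~5]{Mec}
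\begin{equation}\label{eq-conc}
\P(\dist(U,E)>t\mid G')\le2e^{-cNt^2}\qquad(t>0).
\end{equation}

\begin{lemma}\label{lem-bulk}
Let $H$ be a self-adjoint matrix of polynomials, and let $\nu$ be the distribution of $H(u,d)$. There is a sequence $\kappa_N\to0$ such that, outside a negligible event, the empirical measure of $H(U,D)$ is within Wasserstein distance $\kappa_N$ of $\nu$.
\end{lemma}
\begin{proof}
The mean empirical measure converges to $\nu$ by asymptotic freeness \cite{Voi,CS}. The same holds on each component of the group, since components are exchanged by perturbations of bounded rank. The integral of a $1$-Lipschitz function against the empirical measure is $CN^{-1/2}$-Lipschitz in $U$. By \eqref{eq-conc}, its deviations of fixed size have probability at most $e^{-cN^2}$. We conclude with a finite net of test functions, the spectra being uniformly bounded.
\end{proof}

\subsection{Two Ingredients for the Spherical Integral}
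The first ingredient is a volume computation. Let $\rho$ be a positive linear functional on the self-adjoint elements of $M_\ell(\mathcal A)$, and set
$$\cS(\rho)=\sup_{T>0}\{\tau_\ell(\ln T)-\rho(T)+\ell\}.$$
This function is convex and weak-$*$ lower semi-continuous. It equals $-\tau_\ell(\ln R)$ when $\rho=\tau_\ell(R\,\cdot)$ with $R>0$ (see the Appendix).

Fix self-adjoint $\ell\times\ell$ matrices $T_1=\Id,T_2,\dots,T_m$ of polynomials in $D$. Split $w\in(\K^N)^\ell$ into its spike coordinates $\sqrt N\psi_N(w)\in(\K^s)^\ell$ and the remainder $w^0$, and put
$$q_N(w)=\big(N^{-1}\langle w^0,T_i(D^0)w^0\rangle\big)_{i\le m}.$$

\begin{lemma}\label{lem-volume}
For all $t\in\R^m$ and $\psi\in(\K^s)^\ell$,
$$\Lim_{\delta,N}\spd\ln\vol\{w:\|q_N(w)-t\|_2<\delta,\ \|\psi_N(w)-\psi\|_2<\delta\}=\ell-\cS_T(t),$$
where
\begin{equation}\label{eq-dual}
\cS_T(t)=\min_{\rho:\ \rho(T_i(d))=t_i}\cS(\rho)=\sup_{\lambda\in\R^m:\ \lambda\cdot T(d)>0}\{\tau_\ell(\ln\lambda\cdot T(d))-\lambda\cdot t+\ell\}.
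\end{equation}
Moreover, $\cS_T$ is the lower semi-continuous hull of the function obtained by restricting the minimum to $\rho=\tau_\ell(R\,\cdot)$ with $R>0$.
\end{lemma}

The proof is in Appendix~\ref{app}. The second ingredient is the average over a Haar matrix. For positive semi-definite $m\times m$ matrices $\Psi,\Psi'$, let
$$V_\theta(\Psi,\Psi')=\min_{\|C\|<1}\Big\{\theta\|\Psi'^{1/2}-C\Psi^{1/2}\|_2^2+\theta\Tr\Psi(1-C^*C)-\ln\det(1-C^*C)\Big\},$$
where $C\in M_m(\K)$. This is a continuous function of $(\Psi,\Psi')$.

\begin{lemma}\label{lem-haar}
Let $x,y$ be $N\times m$ matrices with $x^*x=N\Psi$ and $y^*y=N\Psi'$. Uniformly for bounded $\Psi,\Psi'$,
$$\spd\ln\E\, e^{-\frac\beta2\theta\|y-U_1x\|_2^2}=-V_\theta(\Psi,\Psi')+o(1).$$
\end{lemma}
\begin{proof}
Use the polar decompositions of $x$ and $y$ and the invariance of Haar measure. They show that $N^{-1}\|y-U_1x\|_2^2$ has the law of
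$$\|\Psi'^{1/2}-C\Psi^{1/2}\|_2^2+\Tr\Psi(1-C^*C),$$
where $C$ is the $m\times m$ corner of $U_1$. For $N\ge2m$, this corner has a density proportional to $\det(1-C^*C)^{\frac\beta2(N-2m+1)-1}$ on the contractions \cite[Ch.~2]{Mec}. Laplace's method gives the limit. It is uniform because the exponent is Lipschitz in $(\Psi^{1/2},\Psi'^{1/2})$ on bounded sets.
\end{proof}

\subsection{Linearization}
Let $\ell=\ell_1+\dots+\ell_k$, and let $X_j,Y_j$ be $\ell_j\times\ell$ matrices of polynomials in $D$. Stack them into $\ell\times\ell$ matrices $X$ and $Y$. The associated \emph{pencil} is
$$L_N=Y(D)-\Big(\bigoplus_{j=1}^k\Id_{\ell_j}\otimes U_j\Big)X(D).$$
We write $\cL$ for the same expression in $(u,d)$.

Every $P-z$ can be reduced to a pencil. Write $P=\sum c_\sm\sm$ as a sum of monomials, and introduce one unknown $w_\sm\in\K^N$ for each suffix $\sm$ of these monomials, including the empty one. Take the row $\sum c_\sm w_\sm-zw_\emptyset$, and the row $w_{a\sm}-aw_\sm$ for each suffix $a\sm$ with first letter $a$. When $a=U_j^*$, multiply the latter by $-U_j$ to get $w_\sm-U_jw_{a\sm}$. Rows without a Haar matrix are put in the first block, with a zero row in $X$. If $\beta=1$ and $z\notin\R$, we identify $\C$ with $\R^2$, which doubles $\ell$.

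The resulting pencil $L^z$ equals $\diag(P-z,\Id)$ up to unitary and unitriangular factors on the left and on the right. These factors and their inverses are bounded. Hence
\begin{equation}\label{eq-lin}
c\min\{1,\smin(P_N-z)\}\le\smin(L^z_N)\le C\smin(P_N-z),
\end{equation}
and $\cL^z$ is invertible if and only if $z\notin\Spec P(u,d)$.

A \emph{profile} is a pair $\omega=(\rho,\psi)$, where $\rho$ is a positive functional as above and $\psi\in(\K^s)^\ell$. It acts on self-adjoint matrices of polynomials in $D$ by
$$\omega(T)=\rho(T(d))+\langle\psi,T(F)\psi\rangle,$$
and we always require $\omega(\Id)=\ell$. Its Gram matrices $\Psi_j,\Psi_j'$ are the self-adjoint $\ell_j\times\ell_j$ matrices defined by
$$\Tr(M\Psi_j)=\omega(X_j^*MX_j),\qquad\Tr(M\Psi_j')=\omega(Y_j^*MY_j)\qquad(M=M^*\in M_{\ell_j}(\K)).$$

\begin{theorem}\label{thm-pencil}
For every pencil, the limit $\Lim_{\eps,N}\spd\ln\P(\smin(L_N)\le\eps)=-I(L)$ exists. If $\cL$ is not invertible, then $I(L)=0$. Otherwise $I(L)=\lim_{\theta\to\infty}I_\theta(L)$, where
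\begin{equation}\label{eq-Itheta}
I_\theta(L)=\min_\omega\Big\{\cS(\rho)+\sum_{j=1}^kV_\theta(\Psi_j,\Psi_j')\Big\}-\ell(1+\ln\theta)-\Delta_L
\end{equation}
and $\Delta_L=\tau_\ell(\ln\cL^*\cL)$.
\end{theorem}

We define $I_P(z)=I(L^z)$. By \eqref{eq-dual}, formula \eqref{eq-Itheta} is a finite-dimensional variational problem. In Section~\ref{sec-closed} we compute the limit in $\theta$ under a non-degeneracy condition.

\section{Proof of Theorem~\ref{thm-pencil}: Upper Bound}
Let $\nu$ be the distribution of $\cL^*\cL$. If $\cL$ is not invertible, then $0\in\supp\nu$, because $\tau$ is a faithful trace. In that case $\smin(L_N)\to0$ in probability by Lemma~\ref{lem-bulk}, and $I(L)=0$.

From now on we assume that $\gamma=\min\supp\nu>0$. Let $\mathcal E_N$ be the good event of Lemma~\ref{lem-bulk} for $L_N^*L_N$, and put $n=\ell N$. With $w$ uniform on the sphere of radius $\sqrt n$ in $\K^n$, define
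$$Z_\theta=\E_w\,e^{-\frac\beta2\theta\|L_Nw\|_2^2}\le1,\qquad Q_\theta=\ell(1+\ln\theta)+\Delta_L .$$

\begin{lemma}\label{lem-annealed}
For every $\theta>0$, $\ \lim_N\spd\ln\E Z_\theta=-I_\theta(L)-Q_\theta$.
\end{lemma}
\begin{proof}
We have $\|L_Nw\|_2^2=\sum_j\|Y_jw-(\Id\otimes U_j)X_jw\|_2^2$. View $X_jw$ and $Y_jw$ as $N\times\ell_j$ matrices, and let $N\Psi_j(w)$ and $N\Psi_j'(w)$ be their Gram matrices. By Fubini's theorem, independence and Lemma~\ref{lem-haar},
$$\E Z_\theta=\E_w\exp\Big(-\frac{\beta N}2\Big(\sum_jV_\theta(\Psi_j(w),\Psi_j'(w))+o(1)\Big)\Big).$$
Choose the list $T$ in Lemma~\ref{lem-volume} so that it spans all the matrices $X_j^*MX_j$ and $Y_j^*MY_j$. The Gram matrices are then continuous functions of $(q_N,\psi_N)$. They are given by the same formulas as for a profile, up to a transposition, which does not affect $V_\theta$.

By uniform continuity, we may replace the sphere by the shell $\{|N^{-1}\|w\|_2^2-\ell|<\delta\}$, with an error in the exponent that vanishes with $\delta$. The shell has volume $\exp(\frac{\beta N}2(\ell+O(\delta)+o(1)))$. Laplace's method based on Lemma~\ref{lem-volume}, followed by $\delta\to0$, gives the claim.
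\end{proof}

\begin{lemma}\label{lem-qlow}
Let $\theta\ge8/\gamma$ and $\eps\le1$. Uniformly on $\mathcal E_N\cap\{\smin(L_N)\le\eps\}$,
$$\spd\ln Z_\theta\ge-Q_\theta-\frac C\theta-C\theta\eps-o(1),$$
where $C$ does not depend on $\theta$ or $\eps$.
\end{lemma}
\begin{proof}
Let $x$ be a unit vector with $\|L_Nx\|_2\le\eps$. Consider the set
$$\mathcal G=\Big\{\xi\in\K^n:\ 0\le\re\langle x,\xi\rangle\le n^{1/4},\ \|\xi\|_2^2\le\frac{8n}{\theta\gamma}\Big\}.$$
The centered Gaussian measure with covariance $(1+\theta L_N^*L_N)^{-1}$ has second moment at most $n/(\theta\gamma)+o(n)$ on $\mathcal E_N$. By symmetry and Markov's inequality, it gives mass at least $1/4$ to $\mathcal G$ for large $N$.

For $\xi\in\mathcal G$, the vector $w=\sqrt n\,x+\xi$ satisfies
$$n\le\|w\|_2^2\le\Big(1+\frac9{\theta\gamma}\Big)n,\qquad\|L_Nw\|_2^2\le\|L_N\xi\|_2^2+C\eps n .$$
The function $\exp(-\frac\beta2\theta\|L_Nw\|_2^2)$ decreases along rays, and a ball of radius $R$ has volume at most $e^{\beta R^2/2}$. Integrating this function over $\sqrt n\,x+\mathcal G$ therefore gives
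$$e^{\frac\beta2(1+\frac9{\theta\gamma})n}Z_\theta\ge\frac14\,e^{-C\theta\eps n}\det(1+\theta L_N^*L_N)^{-\beta/2}.$$
Finally, on $\mathcal E_N$ we have $\frac1N\ln\det(1+\theta L_N^*L_N)\le\ell\ln\theta+\Delta_L+\frac\ell{\theta\gamma}+o(1)$.
\end{proof}

The complement of $\mathcal E_N$ is negligible. Apply Markov's inequality to $Z_\theta$ and use the two lemmas. Letting $\eps\to0$ and then $\theta\to\infty$, we obtain
\begin{equation}\label{eq-ub}
\lim_{\eps\downarrow0}\limsup_{N\to\infty}\spd\ln\P(\smin(L_N)\le\eps)\le-\limsup_{\theta\to\infty}I_\theta(L).
\end{equation}

\section{Proof of Theorem~\ref{thm-pencil}: Lower Bound}
We first bound $Z_\theta$ from above. By monotonicity along rays, $Z_\theta$ is at most the average of the same integrand over the ball of radius $\sqrt n$. This ball has volume $e^{\beta n/2+o(n)}$. Hence, for every $\kappa>0$,
$$Z_\theta\le e^{\frac\beta2(\kappa-1)n+o(n)}\det(\kappa+\theta L_N^*L_N)^{-\beta/2}.$$
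Since $\kappa$ is arbitrary, we have, uniformly on $\mathcal E_N$,
\begin{equation}\label{eq-qup}
\spd\ln Z_\theta\le-Q_\theta+o(1).
\end{equation}

Suppose that $\liminf_\theta I_\theta(L)<\infty$, and fix $\eps>0$. Choose a sequence $\theta\to\infty$ along which the lower limit is attained. Since $Q_\theta$ grows only logarithmically, $I_\theta(L)+Q_\theta<\ell\theta\eps^2$ for all large $\theta$ in this sequence.

On $\{\smin(L_N)>\eps\}$ we have $Z_\theta\le\exp(-\frac{\beta N}2\ell\theta\eps^2)$. By Lemma~\ref{lem-annealed}, this event contributes a vanishing fraction of $\E Z_\theta$. So does the complement of $\mathcal E_N$, because $Z_\theta\le1$. Thus, for large $N$,
$$\tfrac12\E Z_\theta\le\P(\smin(L_N)\le\eps)\,\sup_{\mathcal E_N}Z_\theta .$$
With \eqref{eq-qup}, this yields
$$\liminf_{N\to\infty}\spd\ln\P(\smin(L_N)\le\eps)\ge-\liminf_{\theta\to\infty}I_\theta(L).$$
This bound is trivial if the lower limit is infinite. Together with \eqref{eq-ub}, it shows that $I_\theta(L)$ converges in $[0,\infty]$ and proves Theorem~\ref{thm-pencil}.\qed

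\section{Proof of Theorem~\ref{thm-point}}
Part (i) follows from Theorem~\ref{thm-pencil} and \eqref{eq-lin}. As $\smin(P_N-z)$ is $1$-Lipschitz in $z$, part (i) shows that $I_P$ is lower semi-continuous. It is infinite outside a disc, because $\|P_N\|$ is uniformly bounded.

\medskip\noindent\underline{The zero set.}
The first claim of (iii) is part of Theorem~\ref{thm-pencil}. For the second, let $s=0$, and let $L$ be a pencil with $\cL$ invertible. We must show that $I(L)>0$.

Suppose first that $\beta=2$. The theorem of Collins and Male \cite{CM} states that $(U,D)$ converges strongly to $(u,d)$ almost surely. Hence $\smin(L_N)$ converges to a positive constant. It is a Lipschitz function of $U$, so \eqref{eq-conc} gives $I(L)>0$.

Suppose now that $\beta=1$, and compare $L$ with the pencil that has the same $X,Y,D$ and Haar unitaries. The two pencils have the same $\Delta_L$. By the last statement of Lemma~\ref{lem-volume}, the minimum in \eqref{eq-Itheta} may be replaced by an infimum over $\rho=\tau_\ell(R\,\cdot)$. A real $R$ is also admissible for $\beta=2$, with the same value of $\cS$ and the same Gram matrices. Allowing complex $C$ can only decrease $V_\theta$. Therefore $I_\theta$ for $\beta=1$ is at least $I_\theta$ for $\beta=2$, and again $I(L)>0$.

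\medskip\noindent\underline{The upper bound and the self-adjoint case.}
We always have $\smin(P_N-z)\le\dist(z,\Spec P_N)$. Part (i) and a finite covering therefore give the upper bound in (ii). If $P$ is self-adjoint, the two quantities are equal, which gives the lower bound.

\medskip\noindent\underline{The lower bound in $\Omega_P$.}
Let $z\in\Omega_P$ with $I_P(z)<\infty$, and let $\delta>0$ be small. Choose a bounded connected open set $\mathcal V$ with closure in $\Omega_P$. We require it to contain the closed disc of radius $\delta$ around $z$, and a point $z_0$ with $|z_0|\ge1+\sup_{N,U}\|P_N\|$. By (i) and compactness, there is $\gamma>0$ such that
$$E=\{U:\ \smin(P_N-\zeta)\ge\gamma\text{ for all }\zeta\in\mathcal V\}$$
has probability tending to one. By \eqref{eq-conc}, outside an event of probability $\exp(-\frac{\beta N}2(I_P(z)+1))$, there is $U'\in E$ such that $P_N'=P(U',D)$ satisfies $\|P_N-P_N'\|_2\le C$.

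For $\zeta\in\mathcal V$, consider the regularized determinant
$$f(\zeta)=\det(1+T)\,e^{-\Tr T},\qquad T=T(\zeta)=(P_N-P_N')(P_N'-\zeta)^{-1}.$$
Since $1+T=(P_N-\zeta)(P_N'-\zeta)^{-1}$, the function $f$ is holomorphic and its zeros are eigenvalues of $P_N$. If $x_1,\dots,x_N$ are the squared singular values of $1+T$, then
$$|f|^2=e^{\|T\|_2^2}\prod_ix_ie^{1-x_i}.$$
Each factor of the product is at most $1$, and $\|T\|_2\le C$. Hence $|f|\le C$ on $\mathcal V$, and $|f(z)|\le C\smin(P_N-z)$. At $z_0$, the $x_i$ are bounded below, so $x_ie^{1-x_i}\ge e^{-C(x_i-1)^2}$. Moreover $\sum(x_i-1)^2=\|T+T^*+T^*T\|_2^2\le C$. Thus $|f(z_0)|\ge c$.

The holomorphic functions on $\mathcal V$ with $|f|\le C$ and $|f(z_0)|\ge c$ form a compact family that does not contain $0$. By Hurwitz's theorem, there is $\eps>0$ such that each of them with $|f(z)|\le C\eps$ has a zero within distance $\delta$ of $z$. Consequently,
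$$\P(\dist(z,\Spec P_N)\le\delta)\ge\P(\smin(P_N-z)\le\eps)-e^{-\frac{\beta N}2(I_P(z)+1)},$$
and (i) completes the proof.\qed

\section{Proof of Theorem~\ref{thm-full}}

\subsection{The Gram Matrix of an Orbit}
Let $v_1,\dots,v_s$ be the canonical basis of the spike block. Let $v_0=g/\sqrt N$, where $g\in\K^N$ is a standard Gaussian vector independent of $U$. Denote by $\mathcal W$ the set of formal expressions $\sm v_a$, where $\sm$ is a monomial and $0\le a\le s$. Every $\xi$ in the linear span of $\mathcal W$ defines a random vector $\xi_N\in\K^N$, and we put
$$\varphi_N(\xi,\xi')=\langle\xi_N,\xi_N'\rangle .$$

Let $\mathfrak G$ be the set of positive semi-definite kernels $\varphi$ on $\mathcal W$ with the following properties. The vectors $v_1,\dots,v_s$ are orthonormal. The letters act on the associated Hilbert space through a $*$-representation $\pi_\varphi$, in which each $U_j$ is unitary and $\|\pi_\varphi(D_i)\|\le\sup_N\|D_i\|$. The set $\mathfrak G$ is closed for pointwise convergence and contains $\varphi_N$. If $P$ is self-adjoint and $\chi$ is continuous, polynomial approximation shows that $\|\chi(\pi_\varphi(P))\xi\|_\varphi$ is continuous in $\varphi$.

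\begin{proposition}\label{prop-gram}
The kernel $\varphi_N$ satisfies an LDP in $\mathfrak G$ with a good rate function $h$.
\end{proposition}
\begin{proof}
By the Dawson--G\"artner theorem \cite[Thm.~4.6.1]{DZ}, it suffices to treat the restriction of $\varphi_N$ to the words of length at most $n$. Let $\ell$ be the number of these elements of $\mathcal W$. Take independent standard Gaussian vectors $g_\xi$, and define a noisy orbit $w=(w_\xi)\in(\K^N)^\ell$ by
$$w_{v_0}=g,\qquad w_{v_a}=\sqrt N\,v_a+\theta^{-1/2}g_{v_a}\quad(a\ge1),\qquad w_{e\xi}=e\,w_\xi+\theta^{-1/2}g_{e\xi},$$
where $e$ runs over the letters. Given $U$, the density of $w$ is
$$\theta^{\frac\beta2(\ell-1)N}\exp\Big(-\frac\beta2\Big[\|w_{v_0}\|_2^2+\theta\sum_{a\ge1}\|w_{v_a}-\sqrt Nv_a\|_2^2+\theta\sum_{e,\xi}\|w_{e\xi}-ew_\xi\|_2^2\Big]\Big).$$
The terms involving $U_j$ or $U_j^*$ add up to an expression $\|y-U_jx\|_2^2$, where the columns of $x$ and $y$ are coordinates of $w$. By Lemma~\ref{lem-haar}, the averaged density is therefore
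$$\exp\Big(\frac{\beta N}2\big(G(q_N(w),\psi_N(w))+o(1)\big)\Big),$$
uniformly for $\|w\|_2^2\le CN$. Here $G$ is continuous, for a suitable list $T$. We include in $T$ a basis of the constant self-adjoint matrices, so that $(q_N,\psi_N)$ determines the Gram matrix of $w$.

By Lemma~\ref{lem-volume}, $(q_N,\psi_N)$ satisfies a weak LDP with rate function $\cS_T-\ell-G$. It is exponentially tight, since $w$ is controlled by the Gaussian vectors. By contraction, the Gram matrix of $w/\sqrt N$ satisfies an LDP.

Finally, $\|w_\xi-\sqrt N\xi_N\|_2\le C\theta^{-1/2}\max_{\xi'}\|g_{\xi'}\|_2$. As $\theta\to\infty$, these Gram matrices are thus exponentially good approximations of the restriction of $\varphi_N$. That restriction is exponentially tight, so \cite[Thm.~4.2.16]{DZ} gives the LDP.
\end{proof}

For the polynomials of Theorem~\ref{thm-full}, put $\Sigma_i(\varphi)=\Spec\pi_\varphi(P_i)\cup\supp\mu_{P_i}$. The rate function in that theorem is
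\begin{equation}\label{eq-fullrate}
\mathcal J(K_1,\dots,K_r)=\lim_{\delta\downarrow0}\inf\{h(\varphi):\ d_H(\Sigma_i(\varphi),K_i)\le\delta\text{ for all }i\},
\end{equation}
where $d_H$ is the Hausdorff distance.

\subsection{Removing Hidden Outliers}
The next result shows that, at no extra exponential cost, there are no outliers besides those seen by $\varphi$.

\begin{proposition}\label{prop-hidden}
Let $h(\varphi)<\infty$, let $\cO$ be a neighborhood of $\varphi$, and let $\eps>0$. Then
$$\liminf_{N\to\infty}\spd\ln\P\big(\varphi_N\in\cO,\ \Spec P_{i,N}\subset\Sigma_i(\varphi)^\eps\text{ for all }i\big)\ge-h(\varphi).$$
\end{proposition}
\begin{proof}
Let $\eta>0$ be small, depending only on $\eps$ and the polynomials. Since $h$ is lower semi-continuous, we may shrink $\cO$ so that, for large $N$,
\begin{equation}\label{eq-O}
\P(\varphi_N\in\cO)\le e^{-\frac{\beta N}2(h(\varphi)-\eta)}.
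\end{equation}
We may also assume that $\cO$ involves only words of length at most $n$.

\medskip\noindent\underline{Step 1: Revealing the orbit.}
We reveal each $U_j$ on the span of a finite list $\cB_j$ of formal vectors, which we keep linearly independent for $\varphi$.

We first reveal $v_0$ and start with $\cB_j=\{v_a,U_j^*v_a:1\le a\le s\}$. This list is independent for $\varphi$. Indeed, the $s\times s$ corner $C$ of $U_j$ is a continuous function of $\varphi_N$, and it satisfies an LDP with rate function $-\ln\det(1-C^*C)$. So $h(\varphi)<\infty$ forces $\|C\|<1$ at $\varphi$.

Write $\equiv$ for equality modulo null vectors of $\varphi$. By induction on the length, we attach to each word $\xi$ of length at most $n$ a formal vector $\hat\xi\equiv\xi$ whose value $\hat\xi_N$ has been revealed. Set $\hat v_a=v_a$, and $\widehat{e\xi}=e\hat\xi$ if $e$ is a deterministic letter. For the Haar letters we proceed as follows.
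\begin{itemize}
\item If $\hat\xi\equiv\sum_{b\in\cB_j}c_bb$, set $\widehat{U_j\xi}=\sum c_bU_jb$. Otherwise, add $\hat\xi$ to $\cB_j$, reveal $U_j\hat\xi_N$, and set $\widehat{U_j\xi}=U_j\hat\xi$.
\item If $\hat\xi\equiv\sum_{b\in\cB_j}c_bU_jb$, set $\widehat{U_j^*\xi}=\sum c_bb$. Otherwise, add $U_j^*\hat\xi$ to $\cB_j$, reveal $U_j^*\hat\xi_N$, and set $\widehat{U_j^*\xi}=U_j^*\hat\xi$.
\end{itemize}
Let $\cF$ be the $\sigma$-field generated by all that has been revealed. Let $E_j$ be the span of $\{b_N:b\in\cB_j\}$, and let $\Pi_j$ be the orthogonal projection onto it. Each query depends only on earlier answers. By invariance of Haar measure, given $\cF$ the $U_j$ are therefore independent and uniform among the isometries with the revealed restriction to $E_j$.

Let $A\in\cF$ be the event that the Gram matrix of all the vectors $\hat\xi_N$, $b_N$ and $U_jb_N$ is within $\delta$ of its value under $\varphi$. On $A$, induction on the length gives $\|\xi_N-\hat\xi_N\|_2\le C\sqrt\delta$. Thus $A\subset\{\varphi_N\in\cO\}$ if $\delta$ is small.

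\medskip\noindent\underline{Step 2: An outlier is seen from the revealed spaces.}
Let $\chi_i(x)=\min\{1,\eps^{-1}\dist(x,\Sigma_i(\varphi))\}$, and define
$$\Xi=\sum_{i,j,\sm}\|\Pi_j\,\sm(U,D)\,\chi_i(P_{i,N})\|,$$
where $\sm$ runs over the suffixes of the monomials of $P_1,\dots,P_r$. We claim that there is $c_0>0$, depending only on $\eps$ and the polynomials, such that, uniformly in the conditioning,
\begin{equation}\label{eq-seen}
\P\big(\Xi\le c_0,\ \Spec P_{i,N}\not\subset\Sigma_i(\varphi)^\eps\text{ for some }i\ \big|\ \cF\big)=o(1).
\end{equation}

Let $\mathcal H_0=\K^{N-s}$ be the orthogonal complement of the spike block. The spike block is contained in both $E_j$ and $U_jE_j$. Hence the restriction of $U_j$ to $E_j^\perp$ extends to an isometry $U_j'$ of $\mathcal H_0$, by an $\cF$-measurable isometry from $E_j\cap\mathcal H_0$ onto $U_jE_j\cap\mathcal H_0$.

Draw an independent uniform orthonormal frame in $\mathcal H_0$, of size $\dim(E_j\cap\mathcal H_0)$. Let $O_j$ be an isometry of $\mathcal H_0$ that maps it to a fixed orthonormal basis of $E_j\cap\mathcal H_0$, and that fixes every vector orthogonal to both. Given $\cF$, the matrices $\tilde U_j=U_j'O_j$ are independent and Haar distributed on $\mathcal H_0$. Indeed, $\tilde U_j^{-1}$ sends a fixed frame to a uniform one, and is uniform given that.

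Extend $\tilde U_j$ and $D_i^0$ by zero on the spike block. Let $y$ be a bounded vector determined by $U$ and $v_0$. The random frame is asymptotically orthogonal to $E_j$ and to the components of $y$ and $U_j^*y$ in $E_j^\perp$. Thus, in probability,
$$\|(\tilde U_j-U_j)y\|_2\le2\|\Pi_jy\|_2+o(1),\qquad\|(\tilde U_j^*-U_j^*)y\|_2\le2\|\Pi_jU_j^*y\|_2+o(1).$$
We also have $\|(D_i^0-D_i)y\|_2\le C\|\Pi_1y\|_2$, and likewise for the adjoints.

Suppose that $\Xi\le c_0$ and that $P_{i,N}$ has an eigenvalue $\lambda\notin\Sigma_i(\varphi)^\eps$. Choose a unit eigenvector $x$ as a function of $U$. Then $\chi_i(P_{i,N})x=x$, so $\sum_{j,\sm}\|\Pi_j\sm x\|_2\le c_0$. Replace the letters of each monomial one at a time. The component $x^0$ of $x$ in $\mathcal H_0$ then satisfies
$$\|x^0\|_2\ge1-c_0,\qquad\|(P_i(\tilde U,D^0)-\lambda)x^0\|_2\le Cc_0+o(1),$$
where $C$ depends only on the polynomials and on $\sup\|D_i\|$. For small $c_0$, this places $\lambda$ within $\eps/2$ of $\Spec P_i(\tilde U,D^0)$. By Theorem~\ref{thm-point}(ii)--(iii) applied without spikes, that spectrum lies in $(\supp\mu_{P_i})^{\eps/4}$ with probability tending to one. Since $\lambda\notin\Sigma_i(\varphi)^\eps$, this proves \eqref{eq-seen}.

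\medskip\noindent\underline{Step 3: Conclusion.}
We have $\chi_i(\pi_\varphi(P_i))=0$, and each $\cB_j$ is independent for $\varphi$. So when $\varphi_N$ is close to $\varphi$, the vectors $b_N$ form a well-conditioned basis of $E_j$, and all the vectors $\chi_i(P_{i,N})\sm^*b_N$ are small. Hence there is a neighborhood $\cO'$ of $\varphi$ with
$$\{\varphi_N\in\cO'\}\subset A\cap\{\Xi\le c_0/2\}.$$
By Proposition~\ref{prop-gram}, $\P(\varphi_N\in\cO')\ge e^{-\frac{\beta N}2(h(\varphi)+\eta)}$ for large $N$.

Let $A^+\in\cF$ be the part of $A$ on which $\P(\Xi\le c_0/2\mid\cF)\ge e^{-2\beta\eta N}$. By \eqref{eq-O},
$$\P(A^+)\ge\P(\varphi_N\in\cO')-e^{-2\beta\eta N}\P(A)\ge\tfrac12e^{-\frac{\beta N}2(h(\varphi)+\eta)}.$$
Given $\cF$, the variable $\Xi$ is a Lipschitz function of $U$, because $\|\chi_i(H)-\chi_i(H')\|_2\le\eps^{-1}\|H-H'\|_2$ for self-adjoint $H,H'$. Its Lipschitz constant depends on neither $n$ nor $\eta$. Apply \eqref{eq-conc} to the conditional law of $U$. If $\eta$ is small enough, then on $A^+$ the event $\{\Xi\le c_0\}$ has probability at least $1/2$ in at least one component. Hence $\P(\Xi\le c_0\mid\cF)\ge2^{-k-1}$ on $A^+$.

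By \eqref{eq-seen}, the event in the proposition has probability at least $2^{-k-2}\P(A^+)$ for large $N$. We conclude by letting $\eta\to0$.
\end{proof}

\subsection{The Large Deviation Bounds}
All the spectra lie in a fixed interval, so the state space is compact. It is enough to prove the two bounds for small balls.

\medskip\noindent\underline{Lower bound.}
Let $h(\varphi)<\infty$. Each point of $\Spec\pi_\varphi(P_i)$ has approximate eigenvectors in the span of $\mathcal W$. So there is a neighborhood $\cO$ of $\varphi$ such that $\varphi_N\in\cO$ implies $\Spec\pi_\varphi(P_i)\subset(\Spec P_{i,N})^\eps$ for all $i$. By Lemma~\ref{lem-bulk}, $\supp\mu_{P_i}\subset(\Spec P_{i,N})^\eps$ outside a negligible event.

Proposition~\ref{prop-hidden} now shows that $\max_id_H(\Spec P_{i,N},\Sigma_i(\varphi))\le\eps$ with probability at least $\exp(-\frac{\beta N}2(h(\varphi)+o(1)))$. This is the lower bound with the rate function \eqref{eq-fullrate}.

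\medskip\noindent\underline{Upper bound.}
Let $E$ be the event that $d_H(\Spec P_{i,N},K_i)\le\delta$ for all $i$. We may assume that $\supp\mu_{P_i}\subset K_i^{2\delta}$, since otherwise $E$ is negligible. Choose a finite $\delta$-net of each $K_i$. On $E$, choose for each net point $z$ of $K_i$ a unit eigenvector of $P_{i,N}$ with eigenvalue within $\delta$ of $z$.

The span of these finitely many eigenvectors contains a unit vector $y$ whose scalar product with each of them has modulus at least $c$. Here $c\in(0,1)$ depends only on their number: a random $y$ works with positive probability. Fix $\eta>0$. Given $U$, the projection of $v_0$ onto this span is within $c\eta/2$ of $\eta y$ with probability at least $e^{-2\beta\eta^2N}$, for large $N$.

When this happens, $\varphi_N$ belongs to the set $\mathcal C$ of kernels $\varphi$ with the following two properties, for every $i$. First, $\Spec\pi_\varphi(P_i)\subset K_i^\delta$. Second, the spectral measure of $\pi_\varphi(P_i)$ at $v_0$ gives mass at least $(c\eta/2)^2$ to $[z-\delta,z+\delta]$, for each net point $z$ of $K_i$. The set $\mathcal C$ is closed, and its elements satisfy $d_H(\Sigma_i(\varphi),K_i)\le2\delta$. By Proposition~\ref{prop-gram},
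$$\limsup_{N\to\infty}\spd\ln\P(E)\le4\eta^2-\inf\{h(\varphi):\ d_H(\Sigma_i(\varphi),K_i)\le2\delta\text{ for all }i\}.$$
Letting $\eta\to0$ and then $\delta\to0$ proves part (i).

\medskip\noindent\underline{The largest eigenvalue.}
The LDP for $\lambda_1$ follows from (i) by contraction. Lemma~\ref{lem-bulk} gives $J_P=\infty$ below $r_P$, and clearly $J_P\ge I_P$. For the converse, we adapt the interpolation argument of \cite{CDG,BoG,GHR}.

Let $W_j$ be independent Haar matrices in the identity component of the group, independent of $U$. Choose a logarithm of $W_j$ in the Lie algebra with norm at most $\pi$, and put $U_j(t)=U_j\exp(t\ln W_j)$. For each $t\in[0,1]$, $U(t)$ has the law of $U$. The function $t\mapsto\lambda_1(P(U(t),D))$ is $C$-Lipschitz.

Let $x\ge x_*$. Given $U$, the endpoint $U(1)$ is uniform in the component of $U$. By Theorem~\ref{thm-point}(ii), its largest eigenvalue is at most $x+\eps$ with conditional probability at least $1/2$, for large $N$. A path that starts above $x-\eps$ and ends below $x+\eps$ is within $2\eps$ of $x$ at one of $C/\eps$ fixed times. Hence, for every $y\ge x$,
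$$\P(\dist(y,\Spec P_N)\le\eps)\le\P(\lambda_1\ge x-\eps)\le\frac C\eps\,\P(|\lambda_1-x|\le2\eps).$$
Thus $I_P(y)\ge J_P(x)\ge I_P(x)$, which proves (ii).\qed

\section{Proof of Corollaries~\ref{cor-sum} and~\ref{cor-ring}}\label{sec-closed}

\subsection{The Limit in $\theta$}
For a block diagonal matrix $M=\bigoplus M_j>0$ with $M_j\in M_{\ell_j}(\K)$, set
$$\Theta(M)=\tau_\ell\big(\ln(X^*MX+Y^*MY)(d)\big)-\ln\det M .$$
This is well defined when $\cL$ is invertible, because $\cL^*\cL\le2(X^*X+Y^*Y)(d)$. It is invariant under scaling of $M$.

\begin{proposition}\label{prop-closed}
Suppose that $\cL$ and $(X^*X+Y^*Y)(F)$ are invertible, and that $\Theta(M)\to\infty$ when $\|M\|\|M^{-1}\|\to\infty$. Then
$$I(L)=\inf\Big\{\cS(\rho)+\sum_j\ln\det\Psi_j:\ \Psi_j=\Psi_j'>0\text{ for all }j\Big\}-\Delta_L .$$
\end{proposition}
\begin{proof}
If $\Psi_j=\Psi_j'>0$, the choice $C=(1-(\theta\Psi_j)^{-1})^{1/2}$ gives
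$$V_\theta(\Psi_j,\Psi_j)\le\ell_j(1+\ln\theta)+\ln\det\Psi_j+o(1).$$
This proves the inequality ``$\le$''.

Conversely, suppose that $I(L)<\infty$, and take minimizers $\omega_\theta$ and $C_j$ in \eqref{eq-Itheta}. Form the block diagonal matrices $\Psi,\Psi',C$, and put
$$E=\Psi'^{1/2}-C\Psi^{1/2},\qquad Z=1-C^*C,\qquad M=(\Psi+\theta^{-1})^{-1}.$$
We use the inequality $\Tr(SZ)-\ln\det Z\ge\ell+\ln\det S$, valid for $S>0$. Taking $S=\theta M^{-1}$ and using $\Tr Z\le\ell$ gives
$$\sum_jV_\theta(\Psi_j,\Psi_j')\ge\theta\|E\|_2^2+\ell\ln\theta-\ln\det M .$$
Since $\Psi'\le2E^*E+2\Psi$, we have $\Tr M(\Psi+\Psi')\le3\ell+2\theta\|E\|_2^2$. Test $\cS(\rho)$ with $T=\frac14(X^*MX+Y^*MY)(d)$, and add the result to the previous display. We obtain
$$I_\theta(L)\ge\Theta(M)+\frac\theta2\|E\|_2^2-O(1).$$
The hypothesis implies that $\Theta$ is bounded below. Hence $E\to0$, and the condition number of $M$ stays bounded as $\theta\to\infty$.

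The invertibility assumptions give $\Tr(\Psi+\Psi')=\omega_\theta(X^*X+Y^*Y)\ge c$. Thus $\|\Psi\|$ is bounded below, and then $\Psi\ge c'\Id$ by the bound on the condition number. As $\cS(\rho)\ge0$, the quantity $\theta\Tr\Psi Z-\ln\det(\theta Z)$ is bounded above, so $Z\to0$. It follows that $\Psi'-\Psi\to0$.

Now take $S=\theta\Psi$ in the same inequality. It gives $I_\theta(L)\ge\cS(\rho)+\ln\det\Psi-\Delta_L$. Passing to a weak-$*$ limit point of $\omega_\theta$ proves the inequality ``$\ge$''.
\end{proof}

In both applications, the Gram matrices involve only a commutative subalgebra of $M_\ell(\mathcal A)$. The last expression in \eqref{eq-dual} does not depend on the ambient algebra, so we may minimize $\cS$ in this subalgebra. There $\cS$ is a relative entropy, by the variational formula
$$\sup_{f>0}\Big\{\int\ln f\,\dx\mu-\int f\,\dx\nu+1\Big\}=H(\mu|\nu).$$
The vector $\psi$ adds arbitrary masses at the spikes.

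\subsection{Sums}
The law of the spectrum does not change when $A$ or $B$ is conjugated. We may thus take both matrices diagonal, ordered so that the joint empirical measure of $(A^0,B^0)$ converges to $\mu_A\otimes\mu_B$. Then Assumption~\ref{ass} holds. We use the pencil
$$L_N=\begin{pmatrix}1&-U\\z-A&-UB\end{pmatrix},\qquad Y=\begin{pmatrix}1&0\\z-A&0\end{pmatrix},\qquad X=\begin{pmatrix}0&1\\0&B\end{pmatrix}.$$
Its Schur complement is $(z-P_N)U$. Hence \eqref{eq-lin} holds, and $\Delta_L=2\int\ln|z-x|\,\dx(\mu_A\boxplus\mu_B)$. Moreover $X^*X+Y^*Y\ge\Id$.

We check the condition on $\Theta$. Write $M[x]=\langle(1,x),M(1,x)\rangle$. Then
$$\Theta(M)=\int\ln M[z-x]\,\dx\mu_A+\int\ln M[x]\,\dx\mu_B-\ln\det M .$$
Let $M$ have eigenvalues $1$ and $t\to\infty$, and pass to a subsequence along which its top eigenvector converges. Then $\ln M[x]/\ln t$ is non-negative and tends to $1$, except possibly at one point $x=c$. By Fatou's lemma,
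$$\liminf\frac{\Theta(M)}{\ln t}\ge1-\mu_A(\{z-c\})-\mu_B(\{c\})>0 .$$
So Proposition~\ref{prop-closed} applies.

A profile defines the spectral measure $\nu$ of $A$ in the first coordinate and the spectral measure $\nu'$ of $B$ in the second. The matrices $\Psi'$ and $\Psi$ consist of the moments of order $0,1,2$ of $z-x$ under $\nu$ and of $x$ under $\nu'$, respectively. The conditions $\omega(\Id)=2$ and $\Psi=\Psi'$ say that $\nu,\nu'$ are probability measures, that their means add up to $z$, and that their variances agree. Since $\det\Psi=\Var\nu$, Corollary~\ref{cor-sum} follows.\qed

\subsection{The Single Ring}
By polar decomposition and conjugation, we may assume that $A\ge0$ is diagonal. Let $a$ be the limit of its bulk block. The spectral radius of $ua$ equals $b$ \cite{HL}. Let $|z|>b$, and use the pencil $L_N=z-UA$. Since $\tau((ua)^m)=0$ for all $m\ge1$, we have $\tau(\ln|z-ua|^2)=\ln|z|^2$.

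If $z\in\K$, then $\ell=1$ and the condition on $\Theta$ is empty. Here $\Psi'=|z|^2$, and $\Psi$ is the mean of the spectral measure of $A^2$. Proposition~\ref{prop-closed} gives
$$I_P(z)=\Lambda(|z|^2).$$
The function $\Lambda$ is convex, non-negative, and vanishes only at $b^2$. It is therefore non-decreasing on $[b^2,\infty)$. It is finite and continuous on $(b^2,\max\Sigma)$, and infinite beyond $\max\Sigma$.

It remains to treat $\beta=1$ and $z=|z|e^{i\alpha}\notin\R$. We show that $I_P(z)\ge\Lambda(|z|^2)$. Now $\ell=2$, $X=\Id_2\otimes A$, $Y$ is $|z|$ times the rotation by $\alpha$, and $\Delta_L=2\ln|z|^2$. If $M$ has eigenvalues $1$ and $t\ge1$, then for $x\ge0$,
$$\det(xM+Y^*MY)\ge\max\{|z|^4t,\ x|z|^2t^2\sin^2\alpha\}.$$
Since $\mu\ne\delta_0$, it follows that $\Theta(M)\to\infty$ as $t\to\infty$, and Proposition~\ref{prop-closed} applies.

Take a profile with $\Psi=\Psi'>0$, and define $\Gamma$ by $\Tr(M\Gamma)=\omega(M)$. Then $\det\Psi=|z|^4\det\Gamma$. Choose $G\in GL_2(\R)$ such that $G\Gamma G^*=\Id$ and $G\Psi G^*=\diag(y_1,y_2)$. Then $y_1y_2=|z|^4$. Testing $\cS(\rho)$ with $T=G^*\diag(f_1(a^2),f_2(a^2))G$ gives
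$$\cS(\rho)\ge-\ln\det\Gamma+\Lambda(y_1)+\Lambda(y_2).$$
Hence $\cS(\rho)+\ln\det\Psi-\Delta_L\ge\Lambda(\max_iy_i)\ge\Lambda(|z|^2)$, as claimed.

In all cases $\{|z|>b\}\subset\Omega_P$. The infimum of $I_P$ over $\{|z|\ge r\}$ and its infimum over $\{|z|>r\}$ both equal $\Lambda(r^2)$. Theorem~\ref{thm-point}(ii) now gives Corollary~\ref{cor-ring}.\qed

\appendix
\section{Proof of Lemma~\ref{lem-volume}}\label{app}
In this appendix, $T_i$ stands for $T_i(d)$ unless an argument is shown. Let $R,S>0$ in $M_\ell(\mathcal A)$. The multiplicativity of the Fuglede--Kadison determinant and the inequality $\ln x\le x-1$ give
$$\tau_\ell(\ln R)+\tau_\ell(\ln S)=\tau_\ell(\ln S^{1/2}RS^{1/2})\le\tau_\ell(RS)-\ell,$$
with equality for $S=R^{-1}$. Hence $\cS(\tau_\ell(R\,\cdot))=-\tau_\ell(\ln R)$. In particular,
$$f(t)=\inf\{-\tau_\ell(\ln R):\ R>0,\ \tau_\ell(RT_i)=t_i\text{ for all }i\}$$
is convex, and $f(t)\ge\ell-t_1$. Let $\bar f$ be its lower semi-continuous hull. Denote by $\cS_T(t)$ the minimum in \eqref{eq-dual} and by $g(t)$ the supremum.

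\medskip\noindent\underline{Duality.}
By definition, $g\le\cS_T$. Weak-$*$ compactness and lower semi-continuity give $\cS_T\le\bar f$. By the Fenchel--Moreau theorem,
$$\bar f(t)=\sup_{\lambda\in\R^m}\Big\{-\lambda\cdot t+\inf_{R>0}\big[\tau_\ell(R\,\lambda\cdot T)-\tau_\ell(\ln R)\big]\Big\}.$$
If $\lambda\cdot T$ has a non-zero negative part, take for $R$ the identity plus a large multiple of that part. As $\tau$ is faithful, the inner infimum is $-\infty$. If $\lambda\cdot T\ge0$, take $R=(\lambda\cdot T+\eps)^{-1}$. This bounds the inner infimum by $\ell+\tau_\ell(\ln(\lambda\cdot T+\eps))$. Since $T_1=\Id$, we get $\bar f(t)\le g(t)+\eps t_1$. Therefore $g=\cS_T=\bar f$. The same argument applies in any closed unital $*$-subalgebra containing the $T_i$.

\medskip\noindent\underline{Volume bounds.}
The spike coordinates contribute only a factor polynomial in $N$. If $\lambda\cdot T>0$, strong convergence shows that $\lambda\cdot T(D^0)\ge c\Id$ for large $N$. Chebyshev's inequality then gives
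$$\vol\{w^0:\|q_N-t\|_2<\delta\}\le e^{\frac{\beta N}2(\lambda\cdot t+\|\lambda\|_2\delta)}\det(\lambda\cdot T(D^0))^{-\beta/2}.$$
This yields the upper bound $\ell-g(t)$.

For the lower bound, let $R>0$ be such that $(\tau_\ell(RT_i))_i$ is within $\delta/2$ of $t$. By norm approximation, we may assume that $R$ is a self-adjoint matrix of polynomials. Then $R(D^0)$ is bounded above and below for large $N$. Under the centered Gaussian measure with covariance $R(D^0)$, we have in probability
$$q_N\to(\tau_\ell(RT_i))_i,\qquad N^{-1}\langle w^0,R(D^0)^{-1}w^0\rangle\to\ell .$$
So, on an event of probability tending to one, $\|q_N-t\|_2<\delta$ and the Gaussian density equals $\exp(-\frac{\beta N}2(\ell+\tau_\ell(\ln R)+o(1)))$. The volume of this event is at least $\exp(\frac{\beta N}2(\ell+\tau_\ell(\ln R)-o(1)))$. Optimizing over $R$ and letting $\delta\to0$ gives the lower bound $\ell-\bar f(t)$.\qed

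\begin{thebibliography}{99}
\small
\bibitem{Aus} T.~Austin. Annealed almost periodic entropy. Preprint, 2025.
\bibitem{BBC} S.~Belinschi, H.~Bercovici and M.~Capitaine. On the outlying eigenvalues of a polynomial in large independent random matrices. \emph{Int. Math. Res. Not.}, 2021.
\bibitem{BBCF} S.~Belinschi, H.~Bercovici, M.~Capitaine and M.~F\'evrier. Outliers in the spectrum of large deformed unitarily invariant models. \emph{Ann. Probab.},~45, 2017.
\bibitem{BG} F.~Benaych-Georges. Exponential bounds for the support convergence in the single ring theorem. \emph{J. Funct. Anal.},~268, 2015.
\bibitem{BoG} J.~Boursier and A.~Guionnet. Large deviations for the smallest eigenvalue of a deformed GOE with an outlier. Preprint, 2024.
\bibitem{BP} P.~Bousseyroux and M.~Potters. Phase transitions in non-Hermitian spherical integrals. arXiv:2609.20685.
\bibitem{CM} B.~Collins and C.~Male. The strong asymptotic freeness of Haar and deterministic matrices. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.},~47, 2014.
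\bibitem{CS} B.~Collins and P.~\'Sniady. Integration with respect to the Haar measure on unitary, orthogonal and symplectic group. \emph{Comm. Math. Phys.},~264, 2006.
\bibitem{CDG} N.~Cook, R.~Ducatez and A.~Guionnet. Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.
\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.
\bibitem{GH} A.~Guionnet and J.~Husson. Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.},~48, 2020.
\bibitem{GHR} A.~Guionnet, J.~Husson and J.~Reker. Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices. arXiv:2610.25353.
\bibitem{GKZ} A.~Guionnet, M.~Krishnapur and O.~Zeitouni. The single ring theorem. \emph{Ann. of Math.},~174, 2011.
\bibitem{GM} A.~Guionnet and M.~Ma\"ida. Large deviations for the largest eigenvalue of the sum of two random matrices. \emph{Electron. J. Probab.},~25, 2020.
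\bibitem{GZ} A.~Guionnet and O.~Zeitouni. Support convergence in the single ring theorem. \emph{Probab. Theory Related Fields},~154, 2012.
\bibitem{HL} U.~Haagerup and F.~Larsen. Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras. \emph{J. Funct. Anal.},~176, 2000.
\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.},~162, 2005.
\bibitem{Han} Y.~Han. Large deviations of the spectral radius of iid subgaussian random matrices. arXiv:2610.05498.
\bibitem{Male} C.~Male. The norm of polynomials in large random and deterministic matrices. \emph{Probab. Theory Related Fields},~154, 2012.
\bibitem{Mec} E.~Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.
\bibitem{MP} P.~Mergny and M.~Potters. Right large deviation principle for the top eigenvalue of the sum or product of invariant random matrices. \emph{J. Stat. Mech.}, 2022.
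\bibitem{Voi} D.~Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.},~104, 1991.
\bibitem{WF} Y.~Wei and Y.~Fyodorov. On the mean density of complex eigenvalues for an ensemble of random matrices with prescribed singular values. \emph{J. Phys. A},~41, 2008.
\bibitem{XZ} Y.~Xu and Q.~Zeng. Large deviations for the extremal eigenvalues of Ginibre ensembles. arXiv:2512.12711.
\bibitem{ZS} K.~\.Zyczkowski and H.-J.~Sommers. Truncations of random unitary matrices. \emph{J. Phys. A},~33, 2000.
\end{thebibliography}

\end{document}
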